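\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{thmp}{Theorem 1$'$}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem*{claim*}{Claim}

\newcommand{\Sp}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\WF}{\mathrm{WF}_{A}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Char}{Char}

\begin{document}

\title{Does Cantor's theorem hold on the sphere?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study series of spherical harmonics
\begin{equation}
\sum_{n\geq0}Y_{n}(x)\label{eq:series}
\end{equation}
which converge at every point of the sphere $\Sp^{d}$. For $d\geq6$ such a
series is not determined by its sum: it may converge absolutely to zero
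everywhere without being trivial.
\end{abstract}
\maketitle

\section{Introduction}

A Laplace series on the unit sphere $\Sp^{d}\subset\R^{d+1}$ is a series
(\ref{eq:series}) in which $Y_{n}$ is a real spherical harmonic of degree
$n$. Nothing is assumed about the size of the terms. For $d=1$ this is the
general trigonometric series.

On the circle there are two classical uniqueness theorems. An analytic sum
$\sum_{n\geq0}c(n)e^{int}$ converging to zero almost everywhere is trivial,
by the theorems of Abel and Privalov. This is the starting point for the
study of the class PLA by Kozma and Olevski\u\i\ \cite{KO07}. A general
series may converge to zero almost everywhere (Menshov), but it is trivial
if it does so everywhere (Cantor), see \cite{B64}. The first theorem passes
to holomorphic homogeneous expansions on the sphere of $\mathbb{C}^{m}$, by
restriction to the circles $\{e^{it}z\}$. Our subject is the second.

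On the torus, Cantor's theorem for expansions in eigenfunctions of the
Laplacian holds in every dimension. This is due to Shapiro \cite{S57} and
Cooke \cite{C71} in dimension two, and to Bourgain \cite{B96} in general.
The proofs begin with a Cantor--Lebesgue theorem \cite{C71,C76}, which turns
pointwise convergence into an estimate of the coefficients. The analogous
statement on the sphere is false: the harmonics
$n^{10}x_{3}\,\mathrm{Re}\,(x_{1}+ix_{2})^{n-1}$ tend to zero at every point.
Accordingly, the uniqueness theorems for Laplace series known to us carry an
additional hypothesis. Rudin \cite{R50}, for example, works on $\Sp^{2}$ and
requires that $\sum Y_{n}/n(n+1)$ be the expansion of a continuous function;
see also \cite{S11}. As far as we know, the unrestricted question has
remained open for every $d\geq2$. We answer it for $d\geq6$.

\begin{thm}
\label{thm:main}Let $d\geq6$. There is a Laplace series on $\Sp^{d}$, not
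all of whose terms are zero, such that for every $x\in\Sp^{d}$
\begin{equation}
\sum_{n}Y_{n}(x)=0,\qquad\sum_{n}n^{k}|Y_{n}(x)|<\infty\quad(k=1,2,\dotsc).
\label{eq:null}
\end{equation}
The convergence is locally uniform outside a compact set of Hausdorff
dimension $d-2$.
\end{thm}

So on these spheres even the empty set is a set of multiplicity, in whatever
order the terms are summed. Such series are also plentiful:

\begin{thm}
\label{thm:dense}Let $d\geq6$ and $m\geq2$. In theorem \ref{thm:main} one may
take $Y_{0}=Y_{1}=0$ and prescribe $Y_{2},\dotsc,Y_{m}$ arbitrarily.
\end{thm}

In particular, any harmonic of degree at least two is, at every point, the
sum of a series of harmonics whose degrees are all as large as we wish.

The closest earlier example that we know is the trigonometric series of
\cite{KO18}, which has coefficients tending to zero and converges to zero
everywhere along a subsequence of partial sums. As there, and as in
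\cite{KO07}, we follow Menshov's scheme of successive corrections. Our
corrections, however, are not explicit. They come from a unique continuation
statement by duality, a device of Lax \cite{L56} and Malgrange \cite{M56}.
Unique continuation is proved with the microlocal form of Holmgren's theorem,
whose use in integral geometry goes back to Boman and Quinto \cite{BQ87};
see \cite{AQ96} for spherical means. The main work is to find a geometry in
which each point of the sphere is disturbed by only finitely many
corrections.

The cases $2\leq d\leq5$, including the classical one $d=2$, are not settled
here.

\section{Small perturbations and great circles}

\subsection{A reduction}

From now on $d\geq6$. We write points of $\R^{d+1}$ as
\[
x=(x',x'',x''')\in\R^{3}\times\R^{3}\times\R^{d-5}.
\]

\begin{thmp}
Let $H\neq0$ be a spherical harmonic of degree $m$. There is a Laplace series
with $\int Y_{m}H\neq0$ which satisfies (\ref{eq:null}) whenever $x'\neq0$
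and $x''\neq0$, and converges locally uniformly outside a compact set of
Hausdorff dimension $d-2$.
\end{thmp}

Let us deduce theorems \ref{thm:main} and \ref{thm:dense}. For $m\geq2$ take
$H=x_{1}\,\mathrm{Im}\,(x_{7}+ix_{4})^{m-1}$, which is odd in $x'$ and odd in
$x''$. Replace each $Y_{n}$ by
\[
\sum_{\alpha,\beta=\pm1}\alpha\beta\,Y_{n}(\alpha x',\beta x'',x''').
\]
This multiplies $\int Y_{m}H$ by $4$. The new terms vanish wherever $x'=0$ or
$x''=0$, so (\ref{eq:null}) now holds everywhere. Theorem \ref{thm:main}
follows, with $Y_{m}\neq0$ for any given $m\geq2$.

The series with the convergence properties of theorem \ref{thm:main} form a
rotation invariant linear space. Hence so do their initial segments
$(Y_{0},\dotsc,Y_{m})$. The spaces of harmonics of different degrees are
irreducible and inequivalent, so the space of segments contains each of them
onto which it projects non-trivially. This gives theorem \ref{thm:dense}.

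\subsection{Lemmas}

We use the following notation.

\begin{itemize}
\item Distances on $\Sp^{d}$ are Euclidean. $[E]_{r}$ is the open
$r$-neighborhood of $E$ in $\Sp^{d}$, and $B(x,r)=[\{x\}]_{r}$.
\item $\Pi_{n}$ is the orthogonal projection on harmonics of degree $n$. The
measure on $\Sp^{d}$ is normalized.
\item A \emph{rotation field} is a vector field
$X(x)=(x\cdot e)f-(x\cdot f)e$ with $e,f$ orthonormal. Its flow $e^{tX}$ is
$2\pi$-periodic.
\item $p_{m}(X)=X(X^{2}+1)(X^{2}+4)\dotsm(X^{2}+m^{2})$.
\end{itemize}

Let $\Sigma\subset\Sp^{d}$ be closed. Suppose that a function is smooth near
$y\in\Sigma$, has non-zero gradient there, and that its restriction to
$\Sigma$ has a local extremum at $y$. If $\xi$ is a unit vector parallel to
the gradient we call $(y,\xi)$ a \emph{normal} of $\Sigma$, and the great
circle $\{y\cos t+\xi\sin t\}$ a \emph{normal circle}.

We need three facts from \cite{H90} about the analytic wave front set
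$\WF\phi$ of a distribution. Vectors and covectors are identified by the
metric.

\begin{enumerate}
\item[(H1)] Every normal of $\supp\phi$ belongs to $\WF\phi$ (theorem
8.5.6$'$).
\item[(H2)] If $D$ is a differential operator with analytic coefficients then
$\WF(D\phi)\subset\WF\phi\subset\WF(D\phi)\cup\Char D$ (\S8.4 and theorem
8.6.1).
\item[(H3)] Let a function be holomorphic and $O(|\tau|^{-M})$ at the points
$t+i\tau$, where $t$ is near $0\in\R^{d}$ and $\tau$ is small and lies in an
open convex cone $\Gamma$. Then it has a distributional boundary value as
$\tau\to0$, and every $(t,\xi)$ in the analytic wave front set of this value
satisfies $\tau\cdot\xi\geq0$ for all $\tau\in\Gamma$ (theorems 3.1.15 and
8.4.8).
\end{enumerate}

For a compact $L\subset\Sp^{d}$ let $\G(L)$ be the linear span of the
polynomials and of the distributions
\begin{equation}
D\sum_{n}\Pi_{n}\mu_{n},\label{eq:G}
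\end{equation}
where the $\mu_{n}$ are measures on $L$ whose norms grow at most
polynomially, and $D$ is a product (possibly empty) of rotation fields.
Clearly $\G(L_{1}\cup L_{2})=\G(L_{1})+\G(L_{2})$.

\begin{lem}
\label{lem:circle}If $\phi\in\G(L)$ then every normal circle of $\supp\phi$
meets $L$.
\end{lem}

\begin{proof}
Suppose that the great circle through $y_{0}$ in the direction $\xi$ misses
$L$. By (H1) and (H2) it is enough to show that $(y_{0},\xi)\notin\WF\phi$
for $\phi=\sum\Pi_{n}\mu_{n}$. The average of $((x+ie)\cdot y)^{n}$ over unit
vectors $e\perp x$ is the zonal harmonic of degree $n$ equal to $1$ at $y=x$.
Multiplied by the rank of $\Pi_n$, it is the kernel of $\Pi_{n}$. Hence
\begin{equation}
\phi(y)=\sum_{n}\int(z\cdot y)^{n}\,d\nu_{n}(z),\label{eq:beams}
\end{equation}
where the $\nu_{n}$ are measures of polynomially bounded norms on the compact
set $\{x+ie:x\in L,\,e\perp x,\,|e|=1\}$. By a finite partition of this set
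we may assume that they are all carried by a sufficiently small neighborhood
of one of its points, $z_{0}=x+ie$.

If $|z_{0}\cdot y_{0}|<1$ then (\ref{eq:beams}) converges geometrically in a
complex neighborhood of $y_{0}$, and $\phi$ is analytic there.

Otherwise $y_{0}$ lies on the great circle through $x$ and $e$, and the
gradient $\eta$ of $\arg(z_{0}\cdot y)$ at $y_{0}$ is a unit tangent to this
circle. The circle meets $L$, so $\eta\neq\pm\xi$. Take analytic coordinates
$y=y(t)$ with $y(0)=y_{0}$, orthonormal at this point. There is an open
convex cone $\Gamma$ on which $\tau\cdot\xi<0$ and
$\tau\cdot\eta\geq2c|\tau|$, for some $c>0$. Since $|z\cdot y(t)|\leq1$ for
real $t$, Taylor's formula gives
\[
\log|z\cdot y(t+i\tau)|\leq-\tau\cdot\nabla_{t}\arg(z\cdot y(t))+C|\tau|^{2}
\leq-c|\tau|
\]
for $\tau\in\Gamma$ and $(z,t,\tau)$ near $(z_{0},0,0)$. So the partial sums
of (\ref{eq:beams}) converge locally uniformly in this wedge and are
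uniformly $O(|\tau|^{-M})$. The boundary value of their limit is $\phi$, by
dominated convergence in the integral formula for boundary values (see the
proof of \cite[theorem 3.1.15]{H90}). Now apply (H3).
\end{proof}

\begin{lem}
\label{lem:kill}If $\phi\in\G(L)$ and the rotation field $X$ vanishes on $L$,
then $p_{m}(X)\phi=0$ for some $m$.
\end{lem}

\begin{proof}
The sum in (\ref{eq:G}) is invariant under $e^{tX}$. The conjugate of a
rotation field by $e^{tX}$ is a trigonometric polynomial in $t$ whose
coefficients are vector fields. Hence $\phi\circ e^{tX}$ is a trigonometric
polynomial in $t$. Take $m$ to be at least its degree.
\end{proof}

\begin{lem}
\label{lem:dual}Let $W$ be open and $g\in C^{\infty}(\Sp^{d})$. Suppose that
every $\phi\in\G(L)$ which vanishes on $W$ annihilates $g$. Then for any $k$
and any $\eta>0$ there are $h\in C_{c}^{\infty}(W)$ and $\epsilon>0$ such that
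\begin{align*}
|\Pi_{n}(h-g)| & <\eta &  & \textrm{on }\Sp^{d},\textrm{ for }n\leq k,\\
|\Pi_{n}(h-g)| & <\eta(n+1)^{-k} &  & \textrm{on }[L]_{\epsilon},
\textrm{ for all }n.
\end{align*}
\end{lem}

\begin{proof}
Map a smooth function $f$ to
\[
Tf=\Big(\big((n+1)^{k}\Pi_{n}f|_{L}\big)_{n\geq0},\ (\Pi_{n}f)_{n\leq k}\Big),
\]
an element of the direct sum of $c_{0}(C(L))$ and a finite dimensional space.
A bounded functional on this sum, composed with $T$, is an element of
$\G(L)$. By the Hahn--Banach theorem $Tg$ lies in the closure of
$T(C_{c}^{\infty}(W))$. This gives the inequalities with $L$ in place of
$[L]_{\epsilon}$ and $\eta/2$ in place of $\eta$. It remains to note that
$\sup_{n}(n+1)^{k}|\Pi_{n}(h-g)|$ is a continuous function, because $h-g$ is
smooth.
\end{proof}

\section{Screens}

Here we prove theorem 1$'$. A smooth function will be pushed, by lemma
\ref{lem:dual}, closer and closer to a Cantor set $K$, which its support
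never touches.

\subsection{Plates and leaves}

Let $o=(e_{1}+e_{4})/\sqrt{2}$ and $\Omega=B(o,\frac{1}{10})$. In $\Omega$
both $|x'|$ and $|x''|$ lie strictly between $\frac{1}{2}$ and $1$. For
$c\in\Omega$ define the \emph{plate} with center $c$ and radius $\ell$, and
the \emph{leaf} through $c$, to be respectively
\[
\{x\in\Sp^{d}:x''=c'',\,x'''=c''',\,|x-c|\leq\ell\},\qquad
\Lambda(c)=\{x\in\Sp^{d}:x'\in\R c'\}.
\]
A plate is a two-dimensional cap, and a leaf is a great sphere of codimension
two. We write $\Lambda(E)$ for the union of the leaves through points of $E$.
These objects are said to be of type 1. Type 2 is obtained by exchanging $x'$
and $x''$. Plates are orthogonal to the leaves of their own type, and each
plate \emph{lies in} a leaf of the other type.

\begin{defn*}
Let $E$ be compact, $0<\ell\leq\frac{1}{100}$ and $[E]_{2\ell}\subset\Omega$.
Put $\lambda=\ell/1000$. An \emph{$\ell$-screen} over $E$ is a finite union
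of plates of one type and of radius $\ell$, lying in distinct leaves of the
other type, whose centers belong to $[E]_{\ell/10}$ and come within
$\lambda^{8}$ of every point of this set.
\end{defn*}

Screens of both types exist: take a fine net and perturb it. We state the
next two lemmas for screens of type 1.

In $\Omega$ we use the coordinates $u=x'/|x'|\in\Sp^{2}$ and
$\zeta=(|x'|,x'',x''')\in\Sp^{d-2}$. The Riemannian metric is
$d\zeta^{2}+|x'|^{2}du^{2}$, and
\begin{equation}
|x-y|^{2}=|\zeta(x)-\zeta(y)|^{2}+|x'||y'||u(x)-u(y)|^{2}.\label{eq:metric}
\end{equation}
The \emph{slope} of a unit tangent vector $\xi$ at $y\in\Omega$ is
$\sigma=|\xi'\times u(y)|$, the length of its component along the plate
through $y$. A point $q=y\cos t+\xi\sin t$ satisfies
\begin{equation}
|q'\times u(y)|=\sigma|\sin t|.\label{eq:momentum}
\end{equation}
This has two consequences. First, the whole circle stays within $2\sigma$ of
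$\Lambda(y)$. Second, if it contains a point $q$ with $q'\in\R a$, where
$a\in\Sp^{2}$, and with $|q'|\geq\lambda$ and $|q\pm y|\geq\lambda$, then
$|\sin t|\geq\lambda/2$ and therefore
\begin{equation}
\lambda|a\times u(y)|\leq\sigma\leq\frac{2}{\lambda}|a\times u(y)|.
\label{eq:slope}
\end{equation}

\begin{lem}
\label{lem:screen}Let $P$ be an $\ell$-screen over $E$, $a\in\Sp^{2}$,
$y_{0}\in[E]_{\ell/20}$ and $B=B(y_{0},\lambda)$. Let $\Sigma$ be a closed
set disjoint from $P\cap B$. Suppose that (\ref{eq:slope}) holds for every
normal $(y,\xi)$ of $\Sigma$ with $y\in B$ and $\sigma<\lambda$. Then
$y_{0}\notin\Sigma$.
\end{lem}

\begin{proof}
Let $\Sigma_{1}=\Sigma\cap\overline{B}(y_{0},\lambda/2)$. Given
$y_{1}\in\Sigma_{1}$, choose a plate of $P$ whose center $c$ is within
$\lambda^{8}$ of $y_{1}$. We minimize functions of the form
\[
\Phi(y)=\rho(\zeta(y),\zeta(c))+\chi(u(y)),\qquad\chi(u(y_{1}))=0,\quad
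|\nabla\chi|\leq1,
\]
where $\rho$ is the geodesic distance on $\Sp^{d-2}$. Note that
$\Phi(y_{1})\leq2\lambda^{8}$. The points of $B$ with $\zeta=\zeta(c)$ lie in
the plate, so $\Phi$ is smooth near $\Sigma\cap B$. Hence a local minimum of
$\Phi$ on $\Sigma\cap B$ gives a normal with
$\frac{1}{2}|\nabla\chi|\leq\sigma\leq2|\nabla\chi|$.

Suppose first that $|a\times u(y_{1})|\geq\lambda^{3}$. Take
$\chi=\frac{\lambda}{5}|u-u(y_{1})|^{2}$ and minimize over
$\Sigma\cap\overline{B}(y_{1},\lambda^{3}/4)$. On the boundary of this ball
(\ref{eq:metric}) gives $\Phi\geq\lambda^{7}/80-\lambda^{8}>2\lambda^{8}$, so
the minimum is attained inside. At that point
$|u-u(y_{1})|\leq\lambda^{3}/2$, whence
\[
\sigma\leq\tfrac{2}{5}\lambda^{4}<\tfrac{1}{2}\lambda^{4}\leq
\lambda|a\times u|.
\]
This contradicts (\ref{eq:slope}). Thus $|a\times u|<\lambda^{3}$ on
$\Sigma_{1}$.

Now suppose that $y_{0}\in\Sigma$. By what was just proved,
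$|u-u(y_{0})|\leq3\lambda^{3}$ on $\Sigma_{1}$. Take $y_{1}=y_{0}$ and
$\chi=\frac{\lambda}{4}\,e\cdot u$, where $e\perp u(y_{0})$ is a unit vector,
and minimize over $\Sigma_{1}$. At points of $\Sigma_{1}$ with
$|y-y_{0}|=\lambda/2$ we have $\Phi>\lambda/4$, so again the minimum is
attained inside. There $\lambda/10\leq\sigma\leq\lambda/2$, while
(\ref{eq:slope}) gives $\sigma\leq2\lambda^{2}$. This is impossible.
\end{proof}

\subsection{Unique continuation}

The next lemma is the heart of the proof. It will allow a correction to be
small not only away from a family of leaves, but also on a set $R$ and on
most of $\Lambda(R)$, which is where later corrections are going to be large.

\begin{lem}
\label{lem:main}Let $P$ be an $\ell$-screen over $E$ and $N=[E]_{2\ell}$. Let
$P\subset A\subset V\subset N$, with $A$ compact and $V$ open, and let
$0<\delta<\lambda$. Let $R\subset N$ be a finite union of plates of type 2,
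lying in distinct leaves of type 1, of radius
\[
w<\tfrac{1}{20}\min\{\delta,\dist(A,\Sp^{d}\setminus V)\}.
\]
Assume that the center $x$ of each of these plates satisfies
\begin{equation}
\{|y-x|:y\in A\}\supset[\delta,\ell/2].\label{eq:radii}
\end{equation}
Put $L=L_{0}\cup F\cup R$, where
\begin{align*}
L_{0} & =\{q:\dist(q,\Lambda(N))\geq\ell\},\\
F & =\{q\in\Lambda(R):|q'|\geq\ell,\ \dist(q,N\cup-N)\geq\ell\}.
\end{align*}
If $\phi\in\G(L)$ vanishes on $V\setminus R$, then it vanishes on every
connected open set $O\subset[E]_{\ell/50}\setminus[R]_{\delta}$ which meets
$V$.
\end{lem}

\begin{proof}
The function $u$ is constant on each plate of $R$. Denote by $R_{a}$ the
plate on which $u=a$, by $\Lambda_{a}$ the leaf containing it, and put
$F_{a}=F\cap\Lambda_{a}$. Consider a great circle passing through $y\in N$
with slope $\sigma<\lambda$. By (\ref{eq:momentum}) and its consequences,
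\begin{enumerate}
\item[(a)] it misses $L_{0}$;
\item[(b)] if it meets $F_{a}$, or if it meets $R_{a}$ and
$\dist(y,R_{a})\geq\lambda$, then (\ref{eq:slope}) holds;
\item[(c)] if $\sigma=0$ then it lies in $\Lambda(y)$, and it can meet
$F_{a}\cup R_{a}$ only when $\Lambda(y)=\Lambda_{a}$.
\end{enumerate}

Write $\phi=\phi_{0}+\sum_{b}\phi_{b}$ with $\phi_{0}\in\G(L_{0})$ and
$\phi_{b}\in\G(F_{b}\cup R_{b})$. The rotation field
$X_{b}(x)=(b\times x',0,0)$ vanishes on $\Lambda_{b}$. Fix $a$. Starting from
$D=1$, for each $b\neq a$ in turn replace $D$ by $p_{m}(X_{b})D$, where $m$
is given by lemma \ref{lem:kill} for $D\phi_{b}$. We arrive at an operator
$D_{a}$ such that
\[
D_{a}\phi\in\G(L_{0}\cup F_{a}\cup R_{a}),
\]
and whose principal symbol at $(y,\xi)$ is, up to a constant, a product of
powers of $\det(b,y',\xi')$ over $b\neq a$.

\begin{claim*}
$D_{a}\phi=0$ on $O$ for every $a$.
\end{claim*}

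Let us first see that the claim implies the lemma. If $R$ is a single plate
then $D_{a}=1$ and we are done. Otherwise let $(y,\xi)$ be a normal of
$\supp\phi$ with $y\in O$. If $\sigma=0$ then, by lemma \ref{lem:circle}, (a)
and (c), its circle lies in some $\Lambda_{a}$. If $\sigma>0$ then $y'$ and
$\xi'$ span a plane. By (H1) and (H2) the pair $(y,\xi)$ is characteristic
for every $D_{a}$, so this plane contains two different indices $a$ and $b$.
Hence the circle lies in the hyperplane $\{q'\in\R a+\R b\}$. In both cases
the circle lies in one of finitely many hyperplanes.

Now $\phi$ vanishes on $O\cap V$. If it does not vanish on $O$, its support
has a boundary point in $O$. Take $p\notin\supp\phi$ very close to that point
and outside our hyperplanes. The point of $\supp\phi$ nearest to $p$ lies in
$O$ and carries a normal circle through $p$. This is a contradiction.

It remains to prove the claim. Put $\psi=D_{a}\phi$ and $\Sigma=\supp\psi$,
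and let $x$ be the center of $R_{a}$.

\smallskip\noindent\emph{Step 1. Localization.} We first show that
\begin{equation}
\Sigma\cap V\subset R_{a}.\label{eq:SV}
\end{equation}
We know that $\Sigma\cap V\subset R$. Suppose $y\in\Sigma\cap V\cap R_{b}$
with $b\neq a$. Near $y$ the set $\Sigma$ lies in $R_{b}$, on which $q'$ is
constant. So the function $q\mapsto|q'|$ gives a normal of slope $0$. By (a)
and (c) its circle misses $L_{0}\cup F_{a}\cup R_{a}$, against lemma
\ref{lem:circle}.

By (\ref{eq:SV}), (a), (b) and lemma \ref{lem:circle}, we may apply lemma
\ref{lem:screen} at any $y_{0}\in[E]_{\ell/20}$ with
$|y_{0}-x|\geq3\lambda$. Hence
\[
\Sigma\cap[E]_{\ell/20}\subset B(x,3\lambda).
\]
If $x\notin[E]_{\ell/40}$ this proves the claim. So we may assume that
$B(x,10\lambda)\subset[E]_{\ell/20}$. Then
$\Sigma_{0}=\Sigma\cap B(x,10\lambda)$ is a compact subset of
$B(x,3\lambda)$. We may assume it is non-empty, and we must show that
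$\Sigma_{0}\subset B(x,\delta)$.

\smallskip\noindent\emph{Step 2. Symmetry.} The plate $R_{a}$ spans the
four-dimensional space
\[
U=\R(x',0,x''')\oplus(\{0\}\times\R^{3}\times\{0\}).
\]
Let $Q$ be the orthogonal projection on $U^{\perp}$, and let $G$ be the group
of rotations fixing $U$ pointwise. We show that $\Sigma_{0}$ is
$G$-invariant.

Let $X$ be a rotation field vanishing on $U$. By lemma \ref{lem:kill} there
is an $m$ for which $\psi_{1}=p_{m}(X)\psi$ belongs to $\G(L_{0}\cup F_{a})$.
This distribution vanishes on all of $V$. Indeed, by (\ref{eq:SV}), near a
point $y\in V\cap\supp\psi_{1}$ its support would lie in $R_{a}$. A suitable
function of $q'$ would then give a normal with $0<\sigma<\lambda$. Since
$u(y)=a$, this contradicts lemma \ref{lem:circle}, (a) and (b). Lemma
\ref{lem:screen} now applies at every point of $[E]_{\ell/20}$, and so
$p_{m}(X)\psi=0$ on $B(x,10\lambda)$.

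This ball is $G$-invariant. Consequently, for a test function $f$ supported
in $B(x,10\lambda)\setminus\Sigma_{0}$, the function
$t\mapsto\langle\psi,f\circ e^{tX}\rangle$ is a trigonometric polynomial. It
vanishes for small $t$, hence for all $t$. So $\Sigma_{0}$ is invariant under
the flows $e^{tX}$, and these generate $G$.

\smallskip\noindent\emph{Step 3. Extreme points.} For a unit vector
$p\perp x$ put $h(p)=\max_{y\in\Sigma_{0}}y\cdot p$, so that
$|h(p)|\leq3\lambda$. Write $\overline{y}$ for the projection of $y$ on
$x^{\perp}$. We show that if $Qp\neq0$ and the maximum is attained at $y$,
then
\begin{equation}
|\overline{y}-h(p)p|\leq2w.\label{eq:radial}
\end{equation}

By step 2, $Qy=\kappa Qp$ for some $\kappa\geq0$. The great circle through
$y$ and $p$ is a normal circle of $\Sigma$. It meets $U$ exactly at $\pm q$,
where $q=(y-\kappa p)/|y-\kappa p|$. Its images under $G$ are normal circles
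too. The span of $\Lambda_{a}$ contains $U$ and has dimension $d-1>4$. So we
can rotate $Qp$ to a position arbitrarily close to this span but not in it.
The rotated circle then misses $L_{0}$ and meets $\Lambda_{a}$ only at
$\pm q$. By lemma \ref{lem:circle}, one of these two points lies in
$F_{a}\cup R_{a}$.

Suppose $\kappa\leq10\lambda$. Then $|q-x|\leq26\lambda<\ell$, so
$\pm q\notin F_{a}$, and therefore $q\in R_{a}$. This gives
$|\overline{y}-\kappa p|\leq2w$, which implies (\ref{eq:radial}), and also
$\kappa\leq h(p)+2w<4\lambda$.

Suppose instead that $\kappa>10\lambda$. Since $|Qy|\leq3\lambda$ we have
$|Qp|<0.3$. Let $p_{1}$ be the unit vector in the direction of
$p+\frac{1}{2}Qp$, and let $y_{1}$ and $\kappa_{1}$ correspond to it. Then
\[
1.4|Qp|\leq|Qp_{1}|\leq1.5|Qp|.
\]
Comparing the two maximum problems we get $(y_{1}-y)\cdot Qp\geq0$, that is,
$|Qy_{1}|\geq|Qy|$. Hence $\kappa_{1}\geq\kappa/1.5>4\lambda$, and the
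previous paragraph forces $\kappa_{1}>10\lambda$. So the argument can be
repeated indefinitely. Each time $|Qp|$ grows by a factor of at least $1.4$,
which is absurd. This proves (\ref{eq:radial}).

\smallskip\noindent\emph{Step 4.} The function $h$ is Lipschitz on the unit
sphere of $x^{\perp}$, and its gradient is $\overline{y}-h(p)p$ wherever it
exists. By (\ref{eq:radial}) the oscillation of $h$ is at most $2\pi w$.
Since $\max h=\max_{\Sigma_{0}}|\overline{y}|$, every vector of this length
in $x^{\perp}$ is within $9w$ of the projection of $\Sigma_{0}$. Let
$r=\max_{\Sigma_{0}}|y-x|$. Returning to $\Sp^{d}$, we see that every point
at distance $r$ from $x$ is within $10w$ of $\Sigma_{0}$.

If $r\geq\delta$ then by (\ref{eq:radii}) one of these points belongs to $A$.
By the choice of $w$, the nearby point of $\Sigma_{0}$ lies in
$V\setminus R_{a}$, contrary to (\ref{eq:SV}). So $r<\delta$, which proves
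the claim and the lemma.
\end{proof}

\subsection{Proof of theorem 1$'$}

Let $P_{0}=\{o\}$ and $\ell_{1}=\frac{1}{100}$. For $i\geq1$ we shall choose
an $\ell_{i}$-screen $P_{i}$ over $P_{i-1}$, of type 1 for odd $i$ and of
type 2 for even $i$. We always require
\begin{equation}
\ell_{i+1}\leq\min\{\ell_{i}/100,\,M_{i}^{-i}\},\label{eq:ell}
\end{equation}
where $M_{i}$ is the number of plates in $P_{i}$. Put
\[
V_{i}=[P_{i}]_{\ell_{i+1}/100},\qquad N_{i}=[P_{i}]_{2\ell_{i+1}},\qquad
K=\bigcap N_{i}.
\]
Then $\overline{N_{i+1}}\subset N_{i}\subset\Omega$, so $K$ is compact and
the sets $N_{i}$ shrink to it.

Condition (\ref{eq:radii}) will come from the following observation. If $x$
is the center of a plate of $P_{3j+3}$, $j\geq1$, then
\begin{equation}
\{|y-x|:y\in P_{j}\cup\dotsb\cup P_{3j}\}\supset[3\ell_{3j+1},\ell_{j}/2].
\label{eq:chain}
\end{equation}
To see this put $c_{3j+3}=x$ and, going down in $i$, choose a plate
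$\Delta_{i}$ of $P_{i}$, with center $c_{i}$, such that
$\dist(c_{i+1},\Delta_{i})<\ell_{i+1}/10$. By induction
$|x-c_{i}|\leq2\ell_{i}$. The distances from $x$ to the points of
$\Delta_{i}$ fill a segment $[\alpha_{i},\beta_{i}]$, where
\[
\alpha_{i}\leq|x-c_{i+1}|+\ell_{i+1}/10\leq3\ell_{i+1}.
\]
Let $z$ be the point of $\Delta_{i}$ nearest to $x$. The point of the rim of
$\Delta_{i}$ opposite to $z$ is at distance at least
$0.9(|z-c_{i}|+\ell_{i})$ from $z$. Hence
$\beta_{i}\geq|x-c_{i}|+\ell_{i}/2$. So $\beta_{i}\geq\alpha_{i-1}$ for
$j<i\leq3j$, and $\beta_{j}\geq\ell_{j}/2$. This gives (\ref{eq:chain}).

Normalize $H$ so that $\int|H|=1$. Together with the screens we construct
smooth functions $g_{j}$ and numbers $\epsilon_{j}>0$ for $j\geq0$, and
compact sets $L^{(j)}$ for $j\geq1$, such that
\begin{enumerate}
\item[(i)] $\supp g_{j}\subset(V_{j}\cup\dotsb\cup V_{3j})\setminus P_{3j+3}$;
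\item[(ii)] $|\Pi_{n}(g_{j}-g_{j-1})|<2^{-j}$ on $\Sp^{d}$, for $n\leq j+m$;
\item[(iii)] $|\Pi_{n}(g_{j}-g_{j-1})|<2^{-j}(n+1)^{-j}$ on
$[L^{(j)}]_{\epsilon_{j}}$, for all $n$;
\item[(iv)] $N_{3j}\cap\supp g_{j-1}=\emptyset$ and
$\ell_{3j+1}<\epsilon_{j-1}/10$,
\end{enumerate}
the last three conditions being required for $j\geq1$. To begin, choose any
$P_{1},P_{2},P_{3}$, put $\epsilon_{0}=1$, and take
$g_{0}\in C_{c}^{\infty}(V_{0}\setminus P_{3})$ with $\int g_{0}H=2$.

Suppose that $P_{0},\dotsc,P_{3j}$, $g_{j-1}$ and $\epsilon_{j-1}$ are known.
By a partition of unity write $g_{j-1}=g+\widetilde{g}$, where both parts are
supported in $\supp g_{j-1}$, the first inside $V_{j-1}$ and the second
inside $V_{j}\cup\dotsb\cup V_{3j-3}$. (For $j=1$ the second part is zero.)

Let $y\in\supp g$. The set $B(y,\ell_{j}/100)\setminus P_{3j}$ is connected,
since plates have codimension at least two. It lies in
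$[P_{j-1}]_{\ell_{j}/50}$ and meets $V_{j}$, which is already defined. Hence
$\supp g$ is covered by finitely many connected open subsets of
$[P_{j-1}]_{\ell_{j}/50}$, each of which meets $V_{j}$ and has positive
distance from $P_{3j}$. Choose a positive
$\delta<\min\{\ell_{j}/1000,\epsilon_{j-1}\}$ so small that
$[P_{3j}]_{2\delta}$ misses these sets and also $\supp g_{j-1}$. Then choose
$P_{3j+1}$ with $\ell_{3j+1}<\delta/10$. This ensures (iv) and determines
\[
A=P_{j}\cup\dotsb\cup P_{3j},\qquad V=V_{j}\cup\dotsb\cup V_{3j}.
\]
Finally choose $P_{3j+2}$, and choose $R=P_{3j+3}$ with
$\ell_{3j+3}<\frac{1}{20}\min\{\delta,\dist(A,\Sp^{d}\setminus V)\}$.

The screens $P_{j}$ and $R$ have opposite types, and (\ref{eq:radii}) follows
from (\ref{eq:chain}). So lemma \ref{lem:main} applies with $E=P_{j-1}$,
$P=P_{j}$ and $N=N_{j-1}$, the types being exchanged if $j$ is even. Let
$L^{(j)}$ be the set $L$ of that lemma. Since
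$[R]_{\delta}\subset[P_{3j}]_{2\delta}$, every $\phi\in\G(L^{(j)})$ which
vanishes on $V\setminus R$ vanishes near $\supp g$. Apply lemma
\ref{lem:dual} with $W=V\setminus R$, $k=j+m$ and $\eta=2^{-j}$. It gives $h$
and $\epsilon_{j}$ such that $g_{j}=h+\widetilde{g}$ satisfies (i)--(iii).
This completes the induction.

By (ii) the limits $Y_{n}=\lim_{j}\Pi_{n}g_{j}$ exist, and
$\int Y_{m}H\geq1$. Fix $x\in\Sp^{d}$ with $x'\neq0$ and $x''\neq0$.

\begin{claim*}
For all large $j$ we have $g_{j}(x)=0$, and the inequality in (iii) holds at
$x$.
\end{claim*}

If $x\in K$ then $g_{j}(x)=0$ by (iv). Otherwise $x\notin N_{j}$ for large
$j$, and we use (i). For the second assertion we consider odd $j$, the even
case being symmetric. There are three possibilities.

If $x\notin\Lambda(K)$ then $\dist(x,\Lambda(N_{j-1}))\geq\ell_{j}$ for large
$j$, and so $x\in L^{(j)}$.

If $x\in K$ then $x\in N_{3j+3}\subset[P_{3j+3}]_{\epsilon_{j}}$ by (iv), and
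$P_{3j+3}\subset L^{(j)}$. This also covers $x\in-K$, because each spherical
harmonic is even or odd.

It remains to treat $x\in\Lambda(p)\setminus(K\cup-K)$, where $p\in K$. Take
$p_{j}\in P_{3j+3}$ within $2\ell_{3j+4}$ of $p$. For a suitable sign, the
point $q_{j}=(\pm|x'|u(p_{j}),x'',x''')$ of $\Lambda(P_{3j+3})$ satisfies
$|q_{j}-x|\leq4\ell_{3j+4}<\epsilon_{j}$. For large $j$ we have
$|q_{j}'|=|x'|\geq\ell_{j}$ and
$\dist(q_{j},N_{j-1}\cup-N_{j-1})\geq\ell_{j}$. So $q_{j}$ belongs to the
part $F$ of $L^{(j)}$. The claim is proved.

For any $k\geq0$ and all large $j$ it follows that
\[
\sum_{n}(n+1)^{k}|Y_{n}(x)-\Pi_{n}g_{j}(x)|\leq
\sum_{i>j}2^{-i}\sum_{n}(n+1)^{k-i}\leq2^{1-j}.
\]
Since $g_{j}$ is smooth, the numbers $\Pi_{n}g_{j}(x)$ decrease faster than
any power of $n$, and their sum is $g_{j}(x)=0$. This gives (\ref{eq:null}).

Finally, let $Z$ be the union of the leaves of both types through the points
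of $K$. It is compact. A compact set disjoint from $Z$ lies in $L^{(j)}$ for
all large $j$, so the last estimate is uniform on it. For each type and for
infinitely many $i$, the leaves of that type through $K$ lie within
$4\ell_{i+1}$ of the $M_{i}$ leaves containing the plates of $P_{i}$. By
(\ref{eq:ell}) they can be covered by $O(\ell_{i+1}^{-(d-2)-1/i})$ balls of
radius $\ell_{i+1}$. Hence $Z$ has Hausdorff dimension $d-2$.\qed

\begin{rem}
Composing with the map $SO(d+1)\to\Sp^{d}$ we see that uniqueness fails also
for everywhere absolutely convergent Peter--Weyl series on the groups
$SO(n)$, $n\geq7$.
\end{rem}

\begin{rem}
Seven coordinates were needed. Two triples give two families of leaves of
codimension two, so that each leaf is the zero set of a rotation field. One
more coordinate was used in step 3 of lemma \ref{lem:main}. Besides the case
of small $d$, we leave open the question of growth. Lemma \ref{lem:dual}
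gives no bound for $h$, and we do not know whether $\|Y_{n}\|_{\infty}$ in
theorem \ref{thm:main} can be bounded by a power of $n$.
\end{rem}

\begin{thebibliography}{KO18}

\bibitem[AQ96]{AQ96}M. L. Agranovsky and E. T. Quinto, \emph{Injectivity sets
for the Radon transform over circles and complete systems of radial
functions}, J. Funct. Anal. 139 (1996), 383--414.

\bibitem[B64]{B64}N. K. Bary, \emph{A treatise on trigonometric series},
Pergamon Press, 1964.

\bibitem[BQ87]{BQ87}J. Boman and E. T. Quinto, \emph{Support theorems for
real-analytic Radon transforms}, Duke Math. J. 55 (1987), 943--948.

\bibitem[B96]{B96}J. Bourgain, \emph{Spherical summation and uniqueness of
multiple trigonometric series}, Internat. Math. Res. Notices 1996, no.~3,
93--107.

\bibitem[C76]{C76}B. Connes, \emph{Sur les coefficients des s\'eries
trigonom\'etriques convergentes sph\'eriquement}, C. R. Acad. Sci. Paris
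S\'er. A 283 (1976), 159--161.

\bibitem[C71]{C71}R. Cooke, \emph{A Cantor--Lebesgue theorem in two
dimensions}, Proc. Amer. Math. Soc. 30 (1971), 547--550.

\bibitem[H90]{H90}L. H\"ormander, \emph{The analysis of linear partial
differential operators I}, second edition, Springer, 1990.

\bibitem[KO07]{KO07}G. Kozma and A. Olevski\u\i, \emph{Is PLA large?},
arXiv:math/0510130.

\bibitem[KO18]{KO18}G. Kozma and A. Olevski\u\i, \emph{Cantor uniqueness and
multiplicity along subsequences}, arXiv:1804.06902.

\bibitem[L56]{L56}P. D. Lax, \emph{A stability theorem for solutions of
abstract differential equations, and its application to the study of the
local behavior of solutions of elliptic equations}, Comm. Pure Appl. Math. 9
(1956), 747--766.

\bibitem[M56]{M56}B. Malgrange, \emph{Existence et approximation des
solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de
convolution}, Ann. Inst. Fourier 6 (1956), 271--355.

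\bibitem[R50]{R50}W. Rudin, \emph{Uniqueness theory for Laplace series},
Trans. Amer. Math. Soc. 68 (1950), 287--303.

\bibitem[S57]{S57}V. L. Shapiro, \emph{Uniqueness of multiple trigonometric
series}, Ann. of Math. 66 (1957), 467--480.

\bibitem[S11]{S11}V. L. Shapiro, \emph{Fourier series in several variables
with applications to partial differential equations}, CRC Press, 2011.

\end{thebibliography}

\end{document}
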